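\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Cantor spectrum for analytic potentials]{Generic Cantor spectrum for multi-dimensional quasiperiodic operators with analytic potentials}
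\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasiperiodic Schr\"odinger operators on $\ell^2(\Z^d)$ with an analytic sampling function on the circle, a fixed Diophantine frequency vector, and small hopping. We prove that, in every dimension, the spectrum is a Cantor set for a generic sampling function. Moreover, one generic function works for all small values of the hopping outside a set of zero capacity. No symmetry or bound on the number of critical points is assumed.

The proof shows that a spectral interval which survives all small perturbations forces a holomorphic splitting of the dual equation. At suitable complex potentials, this gives two eigenfunctions whose supports remain disjoint under perturbation, which is impossible on a connected lattice.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setting and motivation}
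Fix $\omega\in\R^d$ and a continuous $1$-periodic function $f$. We study the operators
\begin{equation}\label{eq_H}
(H_f(x)\psi)(n)=\ep\sum_{|n'-n|=1}\psi(n')+f(x+n\cdot\omega)\psi(n),\qquad n\in\Z^d,
\end{equation}
on $\ell^2(\Z^d)$, where $x\in\T=\R/\Z$ and $|n|=|n_1|+\dots+|n_d|$. Throughout, $\omega$ is Diophantine: for some $c>0$ and $\tau>d$,
\begin{equation}\label{eq_dio}
\dist(n\cdot\omega,\Z)\ge c|n|^{-\tau},\qquad n\ne0.
\end{equation}
The spectrum $\Sigma_f$ does not depend on $x$, and we ask when it is a Cantor set.

For $d=1$, small $\ep$, and non-constant analytic $f$, it always is. This was shown by Sinai \cite{Sinai} for cosine-like potentials, and by Goldstein and Schlag \cite{GS} for general analytic potentials and almost every frequency. The recent papers \cite{HSY,GJY2} cover fixed Diophantine and arbitrary irrational frequencies. In the picture of \cite{Sinai,GS}, gaps appear where eigenvalue branches of opposite slopes meet. In one dimension such branches must repel, because eigenvalues are simple. For $d\ge2$ there is no such mechanism, and two branches may cross exactly.

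Accordingly, much less is known for $d\ge2$. The examples in \cite{DFG,HLQZ} are separable. The results of \cite{Eli92,Puig} give, by duality, Cantor spectrum for the cosine potential with a generic long-range hopping, but not with the Laplacian. Kachkovskiy, Parnovski, and Shterenberg \cite{KPS} recently proved that \eqref{eq_H} has Cantor spectrum for small $\ep$ and generic monotone sawtooth-type $f$. Their gaps are created by the discontinuity of $f$. For analytic $f$ they suggested, by analogy with multi-frequency operators \cite{GSV}, that Cantor spectrum should be less likely in higher dimensions.

We prove that, at small hopping, Cantor spectrum is generic for analytic potentials in every dimension. Let $\cA_r^\C$ be the space of bounded $1$-periodic holomorphic functions in the strip $|\Im z|<r$, with the supremum norm. Let $\cA_r$ be the real subspace of functions that are real on $\R$.

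\begin{thm}\label{th_main}
Let $d\ge1$, let $\omega$ satisfy \eqref{eq_dio}, and let $f_0\in\cA_r$ have smallest period $1$. There exist $\ep_0>0$ and a neighborhood $\cU\subset\cA_r$ of $f_0$ with the following properties.
\begin{enumerate}
\item For every $\ep\in(0,\ep_0)$ and $E\in\R$, the set $\{f\in\cU\colon E\notin\Sigma_f\}$ is open and dense in $\cU$. In particular, $\Sigma_f$ is a Cantor set for all $f$ in a dense $G_\delta$ subset of $\cU$.
\item For every $f$ in a dense $G_\delta$ subset of $\cU$, the spectrum is a Cantor set for all $\ep\in(0,\ep_0)$ outside a set of zero logarithmic capacity, and hence for almost every $\ep\in(0,\ep_0)$.
\end{enumerate}
\end{thm}

To our knowledge, no operator \eqref{eq_H} with $d\ge2$ and analytic $f$ was previously known to have Cantor spectrum. The theorem has two limitations. It does not decide the question for a prescribed $f$, such as the cosine, and it says nothing about large $\ep$.

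\subsection{The method}
The equation $f(x)=E$ may have many solutions, so a gap between two branches can be covered by other branches. We do not follow individual branches. Instead, we assume that an energy stays in the spectrum for an open set of $f$, and argue in three steps.
\begin{itemize}
\item The slowly growing solutions of the dual equation split into two families which depend holomorphically on $f$ (Theorem \ref{th_split}). They correspond to the increasing and to the decreasing branches.
\item A small imaginary perturbation of $f$ isolates one eigenfunction in each family. The two can then be brought into exact resonance without interference from the other branches (Proposition \ref{prop_cross}).
\item Resonant eigenfunctions from different families have disjoint supports (Lemma \ref{lem_disjoint}). This cannot persist under perturbation (Theorem \ref{th_nogapless}).
\end{itemize}
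The first step is a form of Kotani theory \cite{KS}. Its use to continue Weyl functions through a spectral interval is due to Avila and Jitomirskaya \cite{AJ}. Centers of dual equations were used for this purpose by Ge, Jitomirskaya, and You \cite{GJY1}; see also \cite{LWYZ} for long-range operators. The last step is a variant of the connectivity argument in \cite[Section 5]{KPS}. The only deep result that we use without proof is the localization theorem of Cao, Shi, and Zhang \cite{CSZ}.

\subsection{Structure of the paper}
In Section 2 we reduce the dual equation to an almost reducible cocycle and make a first order calculation. Section 3 constructs the holomorphic splitting. Section 4 discusses the two types of eigenfunctions and produces the resonance. Theorem \ref{th_main} is proved in Section 5.

\section{The dual operator and first order calculations}

\subsection{The setting}
Write $e(t)=e^{2\pi it}$. The standard basis vectors are denoted by $\delta_k$, and $\langle\cdot,\cdot\rangle$ is linear in the first argument. Let $\cE$ be the space of exponentially decaying sequences on $\Z^d$, with any rate of decay.

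\begin{prop}[{\cite[Theorem 1.1]{CSZ}}]\label{prop_loc}
There exist $\ep_0>0$ and a neighborhood $\cU$ of $f_0$ such that, for $f\in\cU$, $0<\ep<\ep_0$, and almost every $x$, the operator $H_f(x)$ has a basis of eigenfunctions in $\cE$.
\end{prop}

The threshold in \cite{CSZ} depends on $f$ only through the constants in the following conditions: a bound for $f$ in a strip; a bound on the number of zeros of $f-E$, with a two-sided comparison between $|f-E|$ and the product of the distances to these zeros; and
$$\max_{l\le s}|\partial_x^l(f(x+y)-f(x))|\ge c'\dist(y,\Z).$$
These constants can be chosen uniformly near $f_0$. For the second condition, the functions $f-E$ form a normal family with no zero limit. For the third, which holds for $f_0$ because its smallest period is $1$, the function $(f(x+y)-f(x))/\sin\pi y$ depends continuously on $f$ in every $C^s$ norm.

For sequences on $\Z$, let $(Su)(k)=u(k+1)$ and $g(S)=\sum_j\hat g(j)S^j$. The dual operator is
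$$
(L_f(\theta)u)(k)=(f(S)u)(k)+\ep W(\theta+k\omega)u(k),\qquad W(\theta)=2\sum_{i=1}^d\cos2\pi\theta_i,
$$
where $\theta\in\T^d$. We have $SL_f(\theta)=L_f(\theta+\omega)S$. For real $f$, Aubry duality gives $\sigma(L_f(\theta))=\Sigma_f$. We allow $f\in\cA_r^\C$, and we absorb the energy into $f$, since $L_f-E=L_{f-E}$.

For $\psi\in\cE$ and $|\Im x|<r$, define the \emph{Bloch sequence}
\begin{equation}\label{eq_bloch}
u^{\psi}_\theta(k)=e(kx)\sum_n\psi(n)e(n\cdot(\theta+k\omega)).
\end{equation}
Then $L_f(\theta)u_\theta^\psi=u_\theta^{H_f(x)\psi}$. A family $u_\theta$ has the form \eqref{eq_bloch} if and only if $Su_\theta=e(x)u_{\theta+\omega}$ and $u_\theta(0)$ is analytic in $\theta$. We will also use the pairings
$$\psi\cdot\phi=\sum_n\psi(n)\phi(n),\qquad [g,a]_x=\sum_ng(x+n\cdot\omega)a(n).$$
The points $n\cdot\omega$ are distinct modulo $1$. Hence a summable sequence $a$ is determined by the numbers $[g,a]_x$, where $g$ runs over trigonometric polynomials.

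\subsection{Reduction to an equation of finite order}
For a function on $\T^d$, let $|a|_h=\sum_n|\hat a(n)|e^{2\pi h|n|}$. For matrices, we also sum over the entries. Given $\rho\in(0,r)$, let $\cB$ be the Banach algebra of sums $X=\sum_ja_jS^j$, acting by
$$(X(\theta)u)(k)=\sum_ja_j(\theta+k\omega)u(k+j),\qquad \|X\|=\sum_j|a_j|_1e^{2\pi\rho|j|}.$$
It acts on sequences of growth $O(e^{2\pi\rho|k|})$, and on the spaces $\ell^2_y=\{u\colon e^{-yk}u(k)\in\ell^2\}$ with $|y|\le2\pi\rho$.

\begin{lem}\label{lem_prep}
Let $F\in\cA_r$, $F\not\equiv0$. There exist $\rho$ and $m\ge0$ such that, for $(f,\ep)$ near $(F,0)$ in $\cA_r^\C\times\C$,
$$L_f=MP,\qquad P=S^m+c_{m-1}S^{m-1}+\dots+c_0,$$
where $M$ is invertible in $\cB$. The factors are holomorphic in $(f,\ep)$. At $(F,0)$, the coefficients $c_j$ are constant and $c_0\ne0$.
\end{lem}
\begin{proof}
Choose $\rho$ so that $F$ has no zeros with $|\Im z|=\rho$. Write $F(z)=M_0(z)P_0(e(z))$, where $P_0$ is the monic polynomial accounting for the zeros in $|\Im z|<\rho$. Then $M_0^{\pm1}\in\cB$. If $\zeta$ is a root of $P_0$, then $(S^j-\zeta^j)/(S-\zeta)$ has norm $O(e^{2\pi\rho|j|})$. Dividing by the factors of $P_0$ one at a time, we write any $X\in\cB$ as $QP_0+R$, with $Q\in\cB$ and $R=\sum_{0\le j<m}a_jS^j$. This representation is unique, as one sees by evaluating at the roots with multiplicity. Thus the derivative of $(M,P)\mapsto MP$ at $(M_0,P_0)$ is an isomorphism, and the inverse function theorem applies.
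\end{proof}

On the spaces above, $L_fu=0$ is equivalent to $Pu=0$. We identify a solution with its initial data $(u(0),\dots,u(m-1))$, whose norm is denoted by $\|u\|$. Then $S$ acts on solutions as the cocycle over $\theta\mapsto\theta+\omega$ given by the companion matrix $A(\theta)$ of $P$. This matrix is close to a constant in the norm $|\cdot|_1$.

\subsection{Almost reducibility}
The next result is a weak form of theorems of Eliasson \cite{Eli01} and Chavaudret \cite{Cha}. We include a proof, which eliminates non-resonant terms as in \cite{HY}. Conjugation means $A\mapsto B(\cdot+\omega)^{-1}AB$ with analytic $B$.

\begin{prop}\label{prop_ar}
Let $A_0\in GL(m,\C)$ and let $|A-A_0|_1$ be sufficiently small. Then $A$ is conjugate to cocycles that are arbitrarily close, uniformly on $\T^d$, to constant diagonal matrices from a fixed compact subset of $GL(m,\C)$.
\end{prop}
\begin{proof}
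Let $D=\diag(d_i)$ with $\|D^{\pm1}\|\le C$, and let $|F|_h\le\beta\le c_0h^{6\tau}$, where $h\le1$ and $c_0$ is small. We show that $D+F$ is conjugate to $D'+F'$, where $|F'|_{h/2}\le\beta^2$ and each diagonal entry of $D'$ has modulus within $2\beta$ of some $|d_j|$. This step can be iterated. A constant conjugation of $A$ provides the initial data.

Call $(i,j,n)$ resonant if $|e(n\cdot\omega)d_j-d_i|<\beta^{1/3}$. Put $Y^+=Y(\cdot+\omega)$. We seek $Y$ with only non-resonant Fourier modes, and $R$ with only resonant ones, such that $(D+F)(1+Y)=(1+Y^+)(D+R)$. This reads
$$Y^+D-DY+R=F+FY-Y^+R.$$
If $X$ denotes the left side, then $|Y|_h\le\beta^{-1/3}|X|_h$ and $|R|_h\le|X|_h$. The contraction principle gives a solution with $|X|_h\le2\beta$.

View a resonant triple as an edge from $i$ to $j$ with label $n$. Let $N_*=c_1\beta^{-1/(3\tau)}$ with small $c_1$. Along a cycle of at most $m+1$ edges with $|n|\le N_*$, the signed sum $n'$ of the labels satisfies $e(n'\cdot\omega)=1+O(\beta^{1/3})$. By \eqref{eq_dio}, $n'=0$. In particular, each pair $(i,j)$ has at most one such label. So there is $N$ with
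$$(10m)^{-m^2-1}N_*\le N\le N_*/(10m)$$
such that no label satisfies $N<|n|\le10mN$. Also, there are $n_i\in\Z^d$ with $|n_i|\le mN$ such that $n=n_i-n_j$ for every edge with $|n|\le N$.

Conjugate $D+R$ by $\diag(e(n_i\cdot\theta))$. The modes with $|n|\le N$ become constant. The remaining ones have $|\cdot|_{h/2}$ norm at most $2\beta e^{-hN}\le\beta^{3m}$. The eigenvalues of the constant part have the required moduli by Gershgorin's theorem. Make this part upper triangular by a unitary matrix, and conjugate by $\diag(1,t,\dots,t^{m-1})$, where $t$ is a small multiple of $\beta^2$. Both the off-diagonal part and the remainder now have norm at most $\beta^2/2$.
\end{proof}

We call a continuous invariant splitting \emph{separated} if the exponential growth rates in its summands lie, uniformly in $\theta$, in disjoint compact intervals. The corresponding projections are Riesz projections of the operator $v\mapsto(Av)(\cdot-\omega)$ on $C(\T^d,\C^m)$. Therefore a separated splitting persists under small perturbations, with nearly the same intervals. It depends holomorphically on parameters and extends holomorphically to complex $\theta$. Its projections commute with every continuous invariant projection.

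\begin{cor}\label{cor_sep}
The Oseledets splitting of $A$ is continuous and separated, and the growth rate in each summand converges uniformly to its Lyapunov exponent.
\end{cor}
\begin{proof}
Given $\delta>0$, conjugate $A$ very close to $\diag(d_i)$. Group the numbers $\log|d_i|$ into clusters of diameter at most $m\delta$, at mutual distances at least $\delta$. Invariant cones give a separated splitting with rates in the $\delta/3$-neighborhoods of the convex hulls of the clusters. For small $\delta$, this is the Oseledets splitting. Now let $\delta\to0$.
\end{proof}

We now fix $\cU$ and $\ep_0$. Take a compact interval $I_0$ containing a neighborhood of the range of $f_0$. Cover the set $\{(f_0-E,0)\colon E\in I_0\}$ by finitely many neighborhoods from Lemma \ref{lem_prep}, small enough for Proposition \ref{prop_ar}. Shrink $\cU$ and $\ep_0$ so that Proposition \ref{prop_loc} holds, $\Sigma_f\subset I_0$, and each $(f-E,\ep)$ with $f\in\cU$, $E\in I_0$, $0<\ep<\ep_0$ lies in one of these neighborhoods. Below we work in one of them. Until the last subsection, $\ep\in(0,\ep_0)$ is fixed.

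If $y\in[-2\pi\rho,2\pi\rho]$ is not a Lyapunov exponent, Corollary \ref{cor_sep} gives an exponential dichotomy. Then $P$ and $L_f(\theta)$ are invertible on $\ell^2_y$. If $0$ is an exponent, there is a non-zero solution of subexponential growth. Then $L_f(\theta)$ is not invertible on $\ell^2$, since invertibility would survive conjugation by $e^{-\delta|k|}$ for small $\delta$. Let $\nu(f)$ be the multiplicity of the exponent $0$. We have shown that
\begin{equation}\label{eq_nu}
\nu(f)=0\iff L_f(\theta)\text{ is invertible on }\ell^2\text{ for all }\theta\in\T^d.
\end{equation}
Since separated splittings persist, $\nu$ is upper semicontinuous.

\subsection{The center and its first variation}
Fix a real $f_*$. Choose $\gamma\in(0,\rho)$ such that all non-zero exponents at $f_*$ have modulus greater than $3\gamma$. For $(f,\theta)$ in a complex neighborhood of $\{f_*\}\times\T^d$, the summand with exponent $0$ continues to a holomorphic summand $\cC_f(\theta)$, which we call the \emph{center}. Its rates lie in $(-\gamma/2,\gamma/2)$, and all other rates lie outside $[-2\gamma,2\gamma]$. Thus $\cC_f(\theta)$ is the space of solutions of $L_f(\theta)u=0$ of growth $O(e^{\gamma|k|})$.

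Let $G_\pm$ be the inverse of $L=L_f(\theta)$ on $\ell^2_{\pm\gamma}$, and put
$$K=G_+-G_-\colon\ell^2_\gamma\cap\ell^2_{-\gamma}\to\cC_f(\theta).$$
Let $\chi_k$ be the multiplication by the indicator of $[k,\infty)$. For $u\in\cC_f(\theta)$, the sequence $[L,\chi_k]u$ equals both $L\chi_ku$ and $-L(1-\chi_k)u$. Hence
\begin{equation}\label{eq_K}
K[L,\chi_k]u=u,\qquad KL\delta_k=0.
\end{equation}
In particular, the vectors $K\delta_k$ span the center.

\begin{lem}\label{lem_first}
Let $\cF_f\subset\cC_f$ be an invariant subbundle with an invariant complement, both continuous in $\theta$ and holomorphic in $f$. Let $\Pi$ be the projection onto $\cF_f$. For $g\in\cA_r^\C$ and small $t\in\C$, the cocycle on $\cF_{f+tg}$ is conjugate, by a bundle isomorphism $1+O(t)$, to a cocycle on $\cF_f$ whose $N$-th iterate is
\begin{equation}\label{eq_first}
u\mapsto S^N\Big(u-t\sum_{k=0}^{N-1}(g(S)u)(k)\,\Pi K\delta_k+O_N(t^2)\|u\|\Big).
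\end{equation}
\end{lem}
\begin{proof}
Define $T_k=\Pi K[L,\chi_k]\colon\cF_{f+tg}\to\cF_f$, with $\Pi$, $K$, $L$ taken at $f$. By \eqref{eq_K}, $T_k=1+O(t)$. Covariance gives $T_0(\theta+N\omega)S^N=S^NT_N(\theta)$, so the conjugated iterate is $S^NT_NT_0^{-1}$. For $u\in\cF_{f+tg}$ we have $Lu=-tg(S)u$. Therefore
$$(T_k-T_{k+1})u=\Pi K\big(u(k)L\delta_k-(Lu)(k)\delta_k\big)=t\,(g(S)u)(k)\,\Pi K\delta_k,$$
and it remains to sum over $k$.
\end{proof}

Taking $N=1$ and $g=-1$, we see that the sum $\lambda_\cF$ of the exponents on $\cF$ satisfies
\begin{equation}\label{eq_var}
\lambda_\cF(f-E)-\lambda_\cF(f)=\Re\Big(E\int_{\T^d}(\Pi K\delta_0)(0)\,d\theta\Big)+O(|E|^2).
\end{equation}
The integral is holomorphic in $f$, so $\lambda_\cF(f-E)$ is harmonic in $E$.

\section{Absence of gaps and holomorphic splitting}

\subsection{The current}
For real $f$ and $\theta$, and sequences of growth $O(e^{\gamma|k|})$, define the Hermitian forms
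$$J_k(u,v)=i\langle[L_f,\chi_k]u,v\rangle,\qquad J=\tfrac12(J_0+J_1).$$
We write $J(u)=J(u,u)$. If $L_fu=Eu$ and $L_fv=E'v$, then
\begin{equation}\label{eq_cons}
J_k(u,v)-J_{k+1}(u,v)=i(\overline{E'}-E)\,u(k)\overline{v(k)}.
\end{equation}
For real $E$, the forms $J_k$ therefore coincide on $\cC_{f-E}$, and the cocycle preserves $J$. In this case $K^*=-K$, and \eqref{eq_K} gives
\begin{equation}\label{eq_dual}
J(u,-iK\delta_k)=u(k),\qquad u\in\cC_{f-E}.
\end{equation}
Thus $J$ is non-degenerate on the center. By continuity, this remains true for small complex $E$.

\subsection{The splitting}
\begin{defn}
A point $f_*\in\cU+\R$ is \emph{gapless} if $\nu$ is constant and positive in a real neighborhood of $f_*$.
\end{defn}

\begin{thm}\label{th_split}
Let $f_*$ be gapless. In a complex neighborhood of $\{f_*\}\times\T^d$, there is a holomorphic invariant splitting $\cC_f(\theta)=\cC_f^+(\theta)\oplus\cC_f^-(\theta)$. For real $f$ and $\theta$, it has the following properties.
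\begin{enumerate}
\item The summands are $J$-orthogonal, and $\pm J$ is positive definite on $\cC_f^\pm(\theta)$.
\item For small $E$ with $\Im E>0$, the solutions in $\cC_{f-E}^\pm(\theta)$ decay as $k\to\pm\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose a small $R>0$. For real $f$ near $f_*$ and real $|E|<R$, all exponents on $\cC_{f-E}$ vanish. Cover $\T^d$ by small balls. Over each, choose a holomorphic frame of the center in which $J$ is close to a diagonal matrix with entries $\pm1$. For real $f,\theta$ and complex $|E|<R$, every maximal positive or negative subspace is then the graph of a matrix of norm at most $2$.

Let $\eta=\Im E\ne0$. By \eqref{eq_nu}, the center splits into its stable and unstable parts, $\cC^s\oplus\cC^u$. By \eqref{eq_cons},
\begin{equation}\label{eq_sum}
J_k(u)=2\eta\sum_{j\ge k}|u(j)|^2\ \text{ on }\cC^s,\qquad J_k(u)=-2\eta\sum_{j<k}|u(j)|^2\ \text{ on }\cC^u.
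\end{equation}
So these are maximal definite subspaces. They are given by bounded holomorphic matrix functions of $E$ in each half-disc, and they have boundary values almost everywhere.

\emph{Step 1: the boundary values are orthogonal.} Let $\eta>0$. Denote by $\ell(E)$ the sum of the moduli of the center exponents, so that $\ell=\lambda_{\cC^u}-\lambda_{\cC^s}$ is harmonic. The top exponents of the center cocycle and of its inverse are upper semicontinuous. Hence $\ell$ tends to $0$ on the real diameter and extends harmonically by reflection. For each fixed $\Re E$, as $\eta\downarrow0$,
\begin{equation}\label{eq_refl}
\ell/\eta=O(1),\qquad \ell/\eta-\partial_\eta\ell\to0.
\end{equation}

Let $k_s(\theta)$ and $k_u(\theta)$ be the suprema of $|u(0)|^2/|J(u)|$ over $\cC^s$ and over $\cC^u$. The shift pulls $J_0$ back to $J_1$, and $J_0(u)=J(u)+\eta|u(0)|^2$, $J_1(u)=J(u)-\eta|u(0)|^2$. Computing the determinants of the cocycle in the metrics $\pm J_0$, we obtain
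\begin{equation}\label{eq_kot}
\ell=\frac12\int\Big(\log\frac{1+\eta k_s}{1-\eta k_s}+\log\frac{1+\eta k_u}{1-\eta k_u}\Big)d\theta\ge\eta\int(k_s+k_u)\,d\theta.
\end{equation}
Apply the definition of $k_s$ at the sites $0,\dots,m-1$, and that of $k_u$ at the sites $1-m,\dots,0$. By the monotonicity in \eqref{eq_sum},
\begin{equation}\label{eq_def}
\|u\|^2\le\kappa(\theta)|J(u)|\ \text{ on }\cC^s\cup\cC^u,\qquad \kappa(\theta)=C\sum_{|j|<m}(k_s+k_u)(\theta+j\omega).
\end{equation}
By \eqref{eq_refl} and \eqref{eq_kot}, $\int\kappa\,d\theta=O(1)$. For $v=v^s+v^u$ we have $J(v^s)-J(v^u)=\Re J(v^s-v^u,v)$. Hence the projections onto $\cC^s$ and $\cC^u$ have norms at most $C\kappa$.

Let $w=w^s+w^u$ be the vector of the center such that $J(u,w)=u(0)$ for all $u$ in the center. By \eqref{eq_dual}, $w=-iK\delta_0+O(\eta)$. Now \eqref{eq_var} and the bound on the projections give
\begin{equation}\label{eq_der}
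\partial_\eta\ell=\int\Re\big(w^s(0)-w^u(0)\big)d\theta+O(\eta)=\int\big(J(w^s)-J(w^u)\big)d\theta+O(\eta).
\end{equation}
On the other hand, $k_s$ is the squared norm of the functional $J(\cdot,w^s)+J(\cdot,w^u)$ on the Hilbert space $(\cC^s,J)$. Expanding it, and doing the same on $(\cC^u,-J)$, we get
\begin{align*}
k_s&=J(w^s)+2\Re J(w^s,w^u)+D,\qquad D:=\sup_{u\in\cC^s}\frac{|J(u,w^u)|^2}{J(u)},\\
k_u&\ge-J(w^u)-2\Re J(w^s,w^u).
\end{align*}
Together with \eqref{eq_refl}, \eqref{eq_kot}, and \eqref{eq_der}, this yields $\int D\,d\theta\to0$.

By Fatou's lemma and \eqref{eq_def}, for almost every real $E$ and $\theta$ the limits $\cC^s(E+i0)$ and $\cC^u(E+i0)$ are definite, and hence transversal. By Fatou's lemma for $D$, the unstable component of $K\delta_0$ is $J$-orthogonal to $\cC^s(E+i0)$. By covariance, the same holds for every $K\delta_k$. These vectors span the center, so
\begin{equation}\label{eq_orth}
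\cC^s(E+i0)\perp_J\cC^u(E+i0).
\end{equation}

\emph{Step 2: continuation in $E$.} By \eqref{eq_cons} with $E'=\overline E$, the spaces $\cC^u(E)$ and $\cC^u(\overline E)$ are $J$-orthogonal, and the same is true for $\cC^s$. Comparing with \eqref{eq_orth} and counting dimensions, we find that almost everywhere
$$\cC^s(E+i0)=\cC^u(E-i0),\qquad \cC^u(E+i0)=\cC^s(E-i0).$$
Bounded holomorphic functions with matching boundary values glue together. So, for almost every $\theta$, the spaces $\cC^s$ and $\cC^u$ continue from the upper half-disc to holomorphic families $\cC^+$ and $\cC^-$ in the disc $|E|<R$. Their matrices are bounded by $2$. By Vitali's theorem, this holds for every $\theta$, with continuous dependence on $\theta$.

For real $E$, the families are invariant, semidefinite, and orthogonal, by continuity. The set of $\theta$ where one of them is degenerate is closed and invariant. It has measure zero by \eqref{eq_def} and Fatou's lemma, so it is empty.

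\emph{Step 3: joint holomorphy.} We use the classical argument of Bernstein for separately analytic functions. Put $p=(f,\theta)$, and expand the matrix of $\cC^\pm$ as $\sum_jZ_j(p)(E-iR/4)^j$. At $E=iR/4$ the splitting is separated. Hence the $Z_j$ are holomorphic in a complex ball around $(f_*,\theta_0)$, for any $\theta_0\in\T^d$, and satisfy $|Z_j|\le C^{j+1}$ there. For real $p$, Step 2 gives $|Z_j|\le2(3R/4)^{-j}$.

Apply the two-constants theorem to $\zeta\mapsto Z_j(\Re p+\zeta\Im p/\|\Im p\|)$ in a half-disc of fixed radius. It gives $|Z_j(p)|\le C(R/2)^{-j}$ for all $p$ in a smaller complex ball. Thus $\cC^\pm$ are jointly holomorphic near $E=0$. Invariance and the fact that $\cC^\pm$ depend only on $f-E$ follow by analytic continuation. Transversality follows by continuity.
\end{proof}

\section{Two types of eigenfunctions}

In this section $f_*$ is gapless, and $f$ lies in the neighborhood from Theorem \ref{th_split}. A solution $\psi\in\cE$ of $H_f(x)\psi=0$ has \emph{type} $\pm$ if $u_\theta^\psi\in\cC_f^\pm(\theta)$ for all $\theta$. Here $f$ and $x$ may be complex. Translating $\psi$ by $n$ replaces $x$ by $x+n\cdot\omega$ and preserves the type.

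\subsection{Disjoint supports}
\begin{lem}\label{lem_disjoint}
Let $\psi$ and $\phi$ be null vectors of the same operator $H_f(x)$, of types $+$ and $-$. Then $\psi(n)\phi(n)=0$ for every $n\in\Z^d$.
\end{lem}
\begin{proof}
Let $L=L_f(\theta)$ and $b_k(u,v)=\sum_j([L,\chi_k]u)(j)v(j)$. If $u'\in\cC_f(-\theta)$, then $v(k)=u'(-k)$ solves the transposed equation, because $W$ is even. Therefore
\begin{equation}\label{eq_b}
b_k(u,v)-b_{k+1}(u,v)=-(Lu)(k)v(k).
\end{equation}
We claim that $b_0(u,v)=0$ for $u\in\cC_f^+(\theta)$ and $u'\in\cC_f^-(-\theta)$. In the situation of Theorem \ref{th_split}(2), both $u$ and $v$ decay at $+\infty$, so this follows from \eqref{eq_b}. By continuity it holds for real $f$, and by analyticity for all $f$.

Take $v_\theta(k)=u^\phi_{-\theta}(-k)$, so that $Sv_\theta=e(-x)v_{\theta+\omega}$. Fix a trigonometric polynomial $g$. Choose sections $u_{t,\theta}\in\cC^+_{f+tg}(\theta)$, holomorphic in $t$, with $u_{0,\theta}=u^\psi_\theta$. The vector $Su_{t,\theta}-e(x)u_{t,\theta+\omega}$ is $O(t)$ and lies in $\cC^+_{f+tg}(\theta+\omega)$. By the claim, its pairing with $v_{\theta+\omega}$ is $O(t^2)$. Hence
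$$b_1(u_{t,\theta},v_\theta)=b_0(u_{t,\theta+\omega},v_{\theta+\omega})+O(t^2).$$
Integrate \eqref{eq_b} with $k=0$ over $\theta$, using $Lu_t=-tg(S)u_t$. The terms of order $t$ give
$$0=\int(g(S)u_\theta^\psi)(0)\,v_\theta(0)\,d\theta=[g,\psi\phi]_x.$$
Since $g$ is arbitrary, $\psi\phi=0$.
\end{proof}

\subsection{Both types occur at a common energy}
Let $X_0\subset\T$ be a $\sigma$-compact set of full measure, invariant under translations by $n\cdot\omega$, on which Proposition \ref{prop_loc} holds for $f_*$. Let $I$ be a small compact interval centered at $0$. The type of an eigenfunction with eigenvalue $E\in I$ refers to $f_*-E$.

The Bloch sequence of such an eigenfunction is bounded, so it lies in the center. Its projections to $\cC^\pm$ are again Bloch sequences. Hence the eigenfunction is a sum of eigenfunctions of the two types.

The cocycle preserves the inner product equal to $\pm J$ on $\cC^\pm$. So the inner product of two Bloch solutions with the same real $x$ does not depend on $\theta$. It follows that there are at most $m$ linearly independent eigenfunctions in $\cE$ for given $x$ and $E$. In particular, for $x\in X_0$, all $\ell^2$ eigenfunctions with eigenvalues in $I$ belong to $\cE$.

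Finally, the definition of $J$ and the identity $\sum_k(\chi_0(k+j)-\chi_0(k))=j$ give
\begin{equation}\label{eq_slope}
\int J(u_\theta^\psi)\,d\theta=\frac1{2\pi}[f_*',|\psi|^2]_x.
\end{equation}
Thus the type of an eigenfunction is the sign of its Hellmann--Feynman slope.

\begin{lem}\label{lem_both}
There exist $E\in I$ and $x_\pm\in X_0$ such that $H_{f_*}(x_\pm)$ has an eigenfunction of type $\pm$ with eigenvalue $E$.
\end{lem}
\begin{proof}
Let $A_\pm$ be the set of $E\in I$ for which a non-zero eigenfunction of type $\pm$ exists for some $x\in X_0$. These sets are $\sigma$-compact, since normalized sequences with $|\psi(n)|\le je^{-|n|/j}$ form a compact set. Write $H=H_{f_*}(x)$ and $V'=\partial_xH$. On covariant families, consider the trace $\mathcal T(Y)=\int\langle Y(x)\delta_0,\delta_0\rangle\,dx$. The density of states measure is $\mathcal N(B)=\mathcal T(\mathbf 1_B(H))$. We have $\mathcal N(I)>0$, because $0\in\Sigma_{f_*}$.

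For every polynomial $q$, we have $\mathcal T(q'(H)V')=\mathcal T(\partial_xq(H))=0$. Hence $\mathcal T(\mathbf 1_B(H)V')=0$ for all Borel sets $B$. Conjugate $\mathbf 1_B(H)V'\mathbf 1_B(H)$ by $e^{itH}$ and average over $t$. This gives
$$\int\sum_{E\in B}\langle V'P_E(x)\delta_0,P_E(x)\delta_0\rangle\,dx=0,$$
where $P_E(x)$ are the eigenprojections. Take $B=I\setminus A_+$. Then each $P_E(x)\delta_0$ has type $-$. By \eqref{eq_slope}, the corresponding term is negative unless $P_E(x)\delta_0=0$. Therefore $\mathcal N(I\setminus A_+)=0$. Likewise $\mathcal N(I\setminus A_-)=0$, so $A_+\cap A_-\ne\varnothing$.
\end{proof}

\subsection{A resonance at a complex potential}
\begin{prop}\label{prop_cross}
There exist $f_1\in\cA_r^\C$ close to $f_*$ and holomorphic maps $f\mapsto x_\pm(f)$, $f\mapsto\psi_\pm(f)$, defined near $f_1$, with the following properties. The maps $\psi_\pm$ take values in an exponentially weighted $\ell^2$ space.
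\begin{enumerate}
\item $\psi_\pm(f)$ is a non-zero null vector of $H_f(x_\pm(f))$ of type $\pm$.
\item The two Bloch solutions span a rank two summand of a separated splitting.
\item $x_+(f_1)=x_-(f_1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Replace $f_*$ by $f_*-E$, with $E$ and $x_\pm$ from Lemma \ref{lem_both}. Translating the eigenfunctions, we may assume that they do not vanish at the origin. Equip $\cC^\pm=\cC_{f_*}^\pm$ with the inner product $\pm J$, so that the cocycle is unitary. Let $\Pi^\pm$ be the projections onto $\cC^\pm$. By \eqref{eq_dual}, the vector $w_k^\pm=\mp i\Pi^\pm K\delta_k$ represents the functional $u\mapsto u(k)$ on $\cC^\pm$.

The map $u_\theta\mapsto Su_{\theta-\omega}$ is a unitary operator on $L^2$ sections of $\cC^\pm$. Let $\sigma^\pm$ be the spectral measure of the section $w_0^\pm$, viewed as a measure on $\T$. Eigenvectors with eigenvalue $e(x)$ are Bloch sequences of $\ell^2$ null vectors $\psi$ of $H_{f_*}(x)$. The inner product of such an eigenvector with $w_0^\pm$ is $\psi(0)$. Thus, for $x\in X_0$, the mass $\sigma^\pm(\{x\})$ is the maximum of $|\psi(0)|^2$ over null vectors of type $\pm$ with $\pm J(u^\psi)\le1$. Let $\psi_\pm$ be a maximizer at $x_\pm$. Using Lemma \ref{lem_disjoint}, we get
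$$\sigma^\pm(\{x_\pm\})=|\psi_\pm(0)|^2>0,\qquad \sigma^\pm(\{x_\mp\})=0.$$
Let $\mathcal P_\pm(\theta)$ be the orthogonal projection in $\cC^\pm(\theta)$ onto the invariant line spanned by $u_\theta^{\psi_\pm}$.

For a trigonometric polynomial $g\ge0$, consider the operator on $\cC^\pm(\theta)$ given by
$$Q_N^\pm[g]u=\frac1N\sum_{k=0}^{N-1}(g(S)u)(k)\,w_k^\pm.$$
Center solutions are bounded and $g(S)\ge0$. Hence $Q_N^\pm[g]$ is within $O(1/N)$ of a non-negative operator. By unique ergodicity, as $N\to\infty$, uniformly in $\theta$,
$$\tr Q_N^\pm[g]\to\int g\,d\sigma^\pm,\qquad \tr\big(\mathcal P_\pm Q_N^\pm[g]\big)\to[g,|\psi_\pm|^2]_{x_\pm}.$$
Take $g_\pm(y)=|\psi_\pm(0)|^{-2}\cos^{2p}\pi(y-x_\pm)$. Then $[g_\pm,|\psi_\pm|^2]_{x_\pm}\ge1$. As $p\to\infty$, we have $\int g_\pm d\sigma^\pm\to1$ and $\int g_\mp d\sigma^\pm\to0$. A non-negative matrix whose trace is almost exhausted by one diagonal entry is close to that entry times the corresponding projection. Fix a small $\delta>0$. For large $p$, and then large $N$, we obtain
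$$\|Q_N^\pm[g_\pm]-\mathcal P_\pm\|<\delta,\qquad \|Q_N^\pm[g_\mp]\|<\delta\qquad\text{for all }\theta.$$

Now let $f=f_*-is(g_+-ag_-)$, where $a\in[1/2,2]$ and $s>0$ is small, chosen after $N$. By \eqref{eq_first}, the $N$-th iterates of the cocycles on $\cC_f^+$ and $\cC_f^-$ are conjugate to
$$S^N\big(1-sN(\mathcal P_++O(\delta))\big)\qquad\text{and}\qquad S^N\big(1-sN(a\mathcal P_-+O(\delta))\big).$$
Here $S^N$ is unitary and preserves the ranges of $\mathcal P_\pm$. By the invariant cone argument, $\cC_f^\pm$ splits into a line, $O(\delta)$-close to the range of $\mathcal P_\pm$, and a complement with rates $O(\delta s)$. The rates on the two lines are $-s(1+O(\delta))$ and $-s(a+O(\delta))$. This splitting is determined by growth rates, so it is invariant under the cocycle itself.

The sum of the two lines is separated from all other summands. It is therefore holomorphic in $(f,\theta)$ near each of these $f$, and so are its intersections with $\cC_f^\pm$. Projecting $u_\theta^{\psi_\pm}$ onto the lines gives non-vanishing analytic sections $v_\theta^\pm$ with $Sv_\theta^\pm=\mu_\pm(\theta)v_{\theta+\omega}^\pm$. The function $\mu_\pm$ is close to $e(x_\pm)$, so it has a logarithm. By \eqref{eq_dio},
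$$\mu_\pm(\theta)=e(x_\pm(f))\exp\big(h_\pm(\theta+\omega)-h_\pm(\theta)\big),$$
where $x_\pm(f)$ and $h_\pm$ are holomorphic in $f$, and $h_\pm$ is analytic in a fixed strip. Then $e^{h_\pm(\theta)}v_\theta^\pm$ are Bloch solutions, and they define $\psi_\pm(f)$.

The rates on the lines equal $-2\pi\Im x_\pm(f)$. Hence $\Im(x_+-x_-)$ changes sign as $a$ runs over $[1/2,2]$. The holomorphic function $a\mapsto x_+-x_-$ is thus non-constant and takes a real value. By the open mapping theorem, at some nearby complex $a$ it takes a value in the dense set $\Z+\Z^d\cdot\omega$. Translating $\psi_-$ gives (3).
\end{proof}

\section{Generic Cantor spectra}

\subsection{There are no gapless points}
We keep the notation of Proposition \ref{prop_cross}, and put $\cZ=\{f\colon x_+(f)=x_-(f)\}$. For $f\in\cZ$, write $x=x_\pm(f)$ and $H=H_f(x)$. This operator is symmetric with respect to the pairing $\psi\cdot\phi$.

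\begin{lem}\label{lem_solve}
For $f\in\cZ$, we have $H\cE=\{\xi\in\cE\colon\xi\cdot\psi_+=\xi\cdot\psi_-=0\}$.
\end{lem}
\begin{proof}
The left side is contained in the right side, which has codimension two in $\cE$. It suffices to show that $H\cE$ has codimension at most two. The equation $H\phi=\xi$ is equivalent to $Pu^\phi=M^{-1}u^\xi$, whose right side is a Bloch sequence. In companion form, it reads
$$e(x)\Phi(\theta+\omega)=A(\theta)\Phi(\theta)+b(\theta),$$
where $b$ is analytic and depends linearly on $\xi$. Decompose this equation along the separated splitting, and then along the two Bloch solutions. On the summands whose rates differ from $\log|e(x)|$, it is solved by a forward or backward Neumann series, which converges in a complex strip. On each of the two lines it becomes $\varphi(\theta+\omega)-\varphi(\theta)=b_\pm(\theta)$. By \eqref{eq_dio}, this has an analytic solution if $b_\pm$ has zero mean.
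\end{proof}

\begin{thm}\label{th_nogapless}
No point is gapless.
\end{thm}
\begin{proof}
Suppose otherwise, and apply Proposition \ref{prop_cross}. Differentiating the eigenvalue equations in a direction $g\in\cA_r^\C$ at a point of $\cZ$, we get
\begin{equation}\label{eq_diff}
(H\dot\psi_\pm)(n)=-(g+\dot x_\pm f')(x+n\cdot\omega)\,\psi_\pm(n).
\end{equation}
Pairing with $\psi_\pm$ gives $[g,\psi_\pm^2]_x+\dot x_\pm[f',\psi_\pm^2]_x=0$. The first term is not identically zero in $g$. Hence $\dot x_\pm=c_\pm[g,\psi_\pm^2]_x$ with $c_\pm\ne0$. By Lemma \ref{lem_disjoint}, $\psi_+$ and $\psi_-$ have disjoint supports on $\cZ$. So $\dot x_+-\dot x_-$ is a non-zero functional of $g$, and $\cZ$ is a smooth complex hypersurface.

By Baire's theorem, there is $f\in\cZ$ which does not lie on the relative boundary of any of the closed sets $\{f\in\cZ\colon\psi_-(f)(n)=0\}$. Fix this $f$, and let $\Lambda$ be the support of $\psi_-$. For $g$ tangent to $\cZ$, the derivative $\dot\psi_-$ vanishes outside $\Lambda$. Also, $\psi_+$ vanishes on $\Lambda$, so $\varnothing\ne\Lambda\ne\Z^d$.

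Call $\xi$ admissible if it has finite support in $\Z^d\setminus\Lambda$ and $\xi\cdot\psi_+=0$. By Lemma \ref{lem_solve}, $\xi=H\phi_\xi$ for some $\phi_\xi\in\cE$. For $g$ tangent to $\cZ$, equation \eqref{eq_diff} gives
$$0=\xi\cdot\dot\psi_-=\phi_\xi\cdot H\dot\psi_-=-[g,\phi_\xi\psi_-]_x-c_-[g,\psi_-^2]_x\,[f',\phi_\xi\psi_-]_x.$$
As a functional of $g$, the right side vanishes on the kernel of $\dot x_+-\dot x_-$, and is therefore a multiple of it. It follows that $\phi_\xi\psi_-$ is a linear combination of $\psi_+^2$ and $\psi_-^2$. So $\phi_\xi$ is proportional to $\psi_-$ on $\Lambda$. Subtracting a multiple of $\psi_-$, we may assume that $\phi_\xi$ vanishes on $\Lambda$.

Choose $n_0\in\Lambda$ with a neighbor outside $\Lambda$. Let $\zeta$ be the restriction of $H\delta_{n_0}$ to $\Z^d\setminus\Lambda$. Then $\zeta\ne0$, because $\ep\ne0$. It is admissible, because $\zeta\cdot\psi_+=(H\psi_+)(n_0)=0$. For every admissible $\xi$,
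$$\phi_\zeta\cdot\xi=\phi_\zeta\cdot H\phi_\xi=\zeta\cdot\phi_\xi=(H\phi_\xi)(n_0)=\xi(n_0)=0.$$
Since $\phi_\zeta$ vanishes on $\Lambda$, it must be a multiple of $\psi_+$. But then $\zeta=H\phi_\zeta=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th_main}}
The set in (1) is open, because $H_f(x)$ is norm continuous in $f$. Suppose that it is not dense. Then $\nu(f-E)\ge1$ on an open set of $f$, by \eqref{eq_nu}. Since $\nu$ is integer-valued and upper semicontinuous, it is constant near a point where it attains its minimum on this set. That point is gapless, which contradicts Theorem \ref{th_nogapless}.

Intersecting over rational $E$, we obtain a dense $G_\delta$ set of $f$ for which $\Sigma_f$ is nowhere dense. The spectrum has no isolated points, since the density of states has no atoms \cite{CS}. This proves (1).

For (2), take $f$ in the intersection of these $G_\delta$ sets over rational $\ep$. Call $\ep$ bad if the spectrum contains an interval. No rational $\ep$ is bad. It is enough to show that, if the set of bad $\ep$ is not polar, then it has an interior point.

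For a bad $\ep$, the function $E\mapsto\nu(f-E)$ is constant and positive on some interval. Hence the bad set is covered by countably many sets $B$ of the following kind. There are $E_0\in\R$, $R>0$, and a compact interval of $\ep$, such that a non-trivial center is defined for $|E-E_0|\le2R$ and complex $\ep$ near this interval. The set $B$ consists of those $\ep$ in the interval for which all center exponents vanish for all real $|E-E_0|\le2R$. It is compact, since a non-zero exponent persists under perturbation. Suppose that $B$ is not polar. By Kellogg's theorem, it contains a point $\ep_*$ which is regular for the Dirichlet problem in its complement. This point is not isolated in $B$.

Let $\ell(E,\ep)$ be the sum of the moduli of the center exponents. For $\Im E>0$ and real $\ep$, formula \eqref{eq_var} shows that $d_E\ell=\Re(\Phi\,dE)$, where $\Phi(E,\ep)$ is jointly holomorphic near each such point. For $\ep\in B$, reflection continues $\Phi$ to the disc $|E-E_0|<R$, with a uniform bound. Expand $\Phi$ in powers of $E-E_0-iR/4$, as in Step 3 of the proof of Theorem \ref{th_split}. The harmonic measure of $B$ tends to $1$ at $\ep_*$. So the two-constants theorem shows that $\Phi$ continues holomorphically to a neighborhood of $(E_0,\ep_*)$.

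Consequently, $\ell$ continues from $\Im E>0$ to a real analytic function near $(E_0,\ep_*)$. For real $E$, this continuation vanishes when $\ep\in B$, and hence for all real $\ep$ near $\ep_*$. Thus $\ell(E+i\eta,\ep)\to0$ as $\eta\downarrow0$ for all real $(E,\ep)$ near $(E_0,\ep_*)$. Since non-zero exponents persist, the center exponents vanish at these points. By \eqref{eq_nu}, every $\ep$ near $\ep_*$ is bad. This contradiction proves (2). \qed

\end{document}
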